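\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\vac}{|\mathbf 0\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title{Energy-proportional cost bounds for the long-time quantum simulation of gapped lattice systems in the trivial phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the cost of simulating a gapped lattice system in the trivial phase grows in time at a rate set by the energy of the state instead of the volume. Let $H$ be a finite-range Hamiltonian on $n$ sites in any dimension. Assume that a gapped path joins it to a product Hamiltonian, and that its ground state stays non-degenerate under weak perturbations. On the states of energy at most $E$ above the ground state, we implement $e^{-itH}$ with error $\eps$ using $(n+Et)\polylog(nt/\eps)$ gates and queries to the local terms. Earlier bounds for this class, including those designed for low-energy states, are of order at least $nt$. The proof passes to a frame in which the ground state is a product state, cuts off the number of excitations by means of the energy, and splits each time step into commuting local gates that fix the vacuum. The bound is sharp up to logarithms in the query model. For this class it proves Lloyd's bound on the growth of circuit complexity, up to logarithms and an additive term that cannot be removed. It also gives a quasi-polynomial classical algorithm for real-time ground state correlations.
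\end{abstract}

\section{Introduction}

Our subject is the cost of solving on a quantum computer the Schr\"odinger equation
\begin{equation}\label{eq:S}
 i\partial_t\psi=H\psi,\qquad H=\sum_{x\in\Lambda}h_x,\qquad \Lambda=(\mathbb Z/L\mathbb Z)^D .
\end{equation}
Here $n=L^D$ is the number of sites, each site carries $\sigma$ qubits, and $\cH$ is the resulting Hilbert space. The term $h_x$ is Hermitian, has norm at most one, and acts on the ball $B_R(x)$ of a fixed radius $R$ in the maximum metric $d$. Let $E_0$ be the lowest eigenvalue of $H$, and let $\Pi_E$ be the spectral projection of $H-E_0$ onto $[0,E]$. The initial data satisfy
\begin{equation}
 \psi(0)\in\Ran\Pi_E .
\end{equation}
The regime $E\ll n$ describes, for instance, the scattering of particles over an interacting vacuum.

For arbitrary initial data, Haah, Hastings, Kothari and Low \cite{HHKL} simulate \eqref{eq:S} with $nt\polylog(nt/\eps)$ gates. The logarithmic factor has since been lowered; see, e.g., \cite{Shen}. For low-energy data, \c{S}ahino\u{g}lu and Somma \cite{SS} and Gong, Zhou and Li \cite{GZL} reduced the number of steps in product formulas, and Mizuta and Kuwahara \cite{MK} found its optimal dependence on the energy. Zlokapa and Somma \cite{ZS} reduced the number of queries to the whole Hamiltonian when its gap can be amplified. Each step or query in these methods acts on the entire lattice, so the gate bounds remain of order at least $nt$. Moreover, the energy in \cite{MK} is measured after shifting every local term to be positive, so that a frustrated ground state already has extensive energy. The case of energy measured from $E_0$ is posed there as an open problem. Encodings with one register per particle, such as \cite{BMTV}, count the particles of a free reference model, and an interacting vacuum typically contains a positive density of these.

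A much smaller cost has long been expected on physical grounds. Lloyd \cite{Lloyd} argued that a system of energy $E$ performs $O(E)$ operations per unit time. Brown, Roberts, Susskind, Swingle and Zhao \cite[Eq.~(2.13)]{BRSSZ} turned this into the conjecture that, for suitable states, the circuit complexity of $e^{-itH}\psi$ grows at a rate bounded by a multiple of $\langle\psi,(H-E_0)\psi\rangle$. Jordan \cite{Jordan} showed with gapless clock Hamiltonians that energy and locality alone do not give such a bound on the speed of computation, and asked which further assumptions restore one. We know of no proof of the conjectured bound for a general class of interacting lattice systems.

We obtain such a proof for stable Hamiltonians in the trivial gapped phase, in every dimension and without a weak coupling or frustration-freeness assumption. The cost is
\begin{equation}\label{eq:main}
 (n+Et)\polylog(nt/\eps).
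\end{equation}
The term $n$ pays for compressing the state into $(1+E)\polylog(nt/\eps)$ qubits and decompressing it at the end. For example, at bounded energy and $t=n$ the cost falls from quadratic to nearly linear in $n$. The proof uses three known tools: quasi-adiabatic continuation \cite{HW,Osborne,BMNS}, the decay estimate of Arad, Kuwahara and Landau \cite{AKL}, and the swap identity of Arrighi, Nesme and Werner \cite{ANW}. The new points are a sharp cut-off on the number of dressed excitations throughout the stable trivial phase, and a time step whose cost depends on this number only.

Section 2 states the assumptions and describes the method. Section 3 bounds the locality errors and the number of excitations. Section 4 proves \eqref{eq:main}, Section 5 gives lower bounds and applications, and Section 6 concludes. Positive constants $c,C$ depend only on $D,\sigma,R$ and on the constants $J,\Delta,\lambda$ introduced below. We take $t\ge1$ and $0<\eps<1/2$, and $\tO(\cdot)$ hides such a constant and a fixed power of $\log(nt/\eps)$.

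\section{The sparse splitting method}

\subsection{The assumptions and the cost model}
Let $\vac$ be the all-zero product state, and set $q_x=1-|0\rangle\langle0|_x$ and $N=\sum_xq_x$. We assume the following.
\begin{itemize}
\item[(A)] There is a path $H(s)=\sum_xh_x(s)$, $0\le s\le J$, with $H(0)=N$ and $H(J)=H$. Here $J$ is an integer, and $h_x(s)$ is Hermitian, supported in $B_R(x)$, of norm at most one, and affine in $s$ between consecutive integers. The lowest eigenvalue of $H(s)$ is simple and is separated from the rest of the spectrum by at least $\Delta>0$.
\item[(B)] There is $\lambda>0$ such that the lowest eigenvalue of $H+\sum_{x}\sum_{r\ge0}\Phi_{x,r}$ is simple whenever the $\Phi_{x,r}$ are Hermitian, supported in $B_r(x)$, and satisfy $\|\Phi_{x,r}\|\le\lambda e^{-\sqrt r}$.
\end{itemize}
Assumption (A) says that $H$ is in the trivial phase, and (B) says that it is in the interior of this phase. By \cite[Theorem 1]{MZ}, for large $L$ the Hamiltonian $N$ keeps a simple ground state and a gap of at least $1/2$ under the perturbations in (B), if $\lambda$ is small. Hence, after rescaling, (A) and (B) hold for every sufficiently weak finite-range perturbation of $N$. Such smallness is not used anywhere below.

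Circuits consist of arbitrary one- and two-qubit gates on any pairs of qubits, with ancillas initialized to zero. A unitary \emph{block-encodes} $X$ with normalization $\alpha$ if its compression to the zero state of the ancillas is $X/\alpha$. The local terms are supplied by a unitary oracle $\cO$. Controlled on an address $x$ and on $j\in\{0,\dots,J\}$, it block-encodes $h_x(j)$ with normalization one, acting on a register of $\sigma|B_R(x)|$ qubits and $O(1)$ ancillas. The \emph{cost} of a circuit is the number of gates plus the number of calls to $\cO^{\pm1}$ or their controlled versions. If the path is translation invariant, $\cO$ is itself a circuit with $O(1)$ gates, and the cost is an ordinary gate count.

A circuit \emph{implements} an isometry $V$ on a subspace with error $\eta$ if it sends $\psi\otimes|0\rangle$ to within $\eta\|\psi\|$ of $V\psi\otimes|0\rangle$ for each $\psi$ in that subspace. Such errors add under composition.

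\subsection{The dressed evolution}
We recall quasi-adiabatic continuation \cite{HW,BMNS}. Fix a real even function $f$ such that $\int f=1$, $|f(u)|\le Ce^{-c|u|^{3/4}}$, and the Fourier transform of $f$ vanishes outside $(-\Delta,\Delta)$. The inverse transform of a suitable bump function of Gevrey order $4/3$ will do. Put $W(u)=\operatorname{sgn}(u)\int_{|u|}^\infty f$. Then $W$ is odd, $|W(u)|\le Ce^{-c|u|^{3/4}}$, and $\int W(u)e^{i\omega u}du=i/\omega$ for $|\omega|\ge\Delta$. Define
\begin{equation}\label{eq:A}
 A(s)=-\int_{\mathbb R}W(u)e^{iuH(s)}H'(s)e^{-iuH(s)}du,\qquad iQ'(s)=A(s)Q(s),\quad Q(0)=1 .
\end{equation}
First-order perturbation theory shows that the parallel transported ground state of $H(s)$ solves $i\Omega'=A\Omega$. Thus, with $Q=Q(J)$, the vector $\Omega=Q\vac$ is the ground state of $H$. The dressed propagator
\begin{equation}\label{eq:U}
 U_\tau=Q^\dagger e^{-i\tau(H-E_0)}Q
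\end{equation}
satisfies $U_\tau\vac=\vac$.

\subsection{The splitting and the encoding}
On $\cH\otimes\cH$, let $S_x$ exchange the two copies of the site $x$, and let $S=\prod_xS_x$. For a unitary $V$ on $\cH$, set
\[
 \Gamma_x[V]=(V^\dagger\otimes1)S_x(V\otimes1).
\]
These unitaries commute, and their product is $(V^\dagger\otimes V)S$. This gives the identity of \cite{ANW},
\begin{equation}\label{eq:swap}
 V\otimes V^\dagger=S\prod_{x\in\Lambda}\Gamma_x[V].
\end{equation}
We use it because every single factor $\Gamma_x[U_\tau]$ fixes $\vac\otimes\vac$. A factor located in an empty region can therefore be skipped. This is false for the factors of an ordinary product formula.

In a computational basis state of $\cH\otimes\cH$, call a site \emph{occupied} if its $2\sigma$ bits are not all zero. For $M\le n$, let $\cH^{(M)}$ be the span of the basis states with at most $M$ occupied sites. We encode such a state by the list of records (flag $1$, site, content) of its occupied sites, sorted by site and padded to length $M$ with all-zero blank records. This defines an isometry $\cE$ from $\cH^{(M)}$ into $O(M\log(2n))$ qubits.

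With $T=\lceil t\rceil$ and $\tau=t/T$, the method is as follows.
\begin{enumerate}
\item Apply $Q^\dagger\otimes Q$ to $\psi\otimes\vac$, and set aside the second factor $\Omega$.
\item Adjoin a fresh copy of $\vac$ to $Q^\dagger\psi$, and apply $\cE$.
\item Apply $T$ times, in the encoded form, a local approximation of \eqref{eq:swap} with $V=U_\tau$.
\item Undo stages 2 and 1.
\end{enumerate}

\section{Uniform bounds}

\subsection{For the locality errors}
We need the following consequence of the Lieb--Robinson bound. It is \cite[Theorem 3.4]{NSY} with the decay function $(1+r)^{-D-1}e^{-c_0r^\theta/4}$.

\begin{lemma}\label{lem:LR}
Let $0<\theta\le1$. Let $\Psi_{y,r}(s)$ be Hermitian, piecewise continuous in $s$, supported in $B_r(y)$, and of norm at most $C_0e^{-c_0r^\theta}$. Let $V(s)$ be the propagator of $\sum_{y,r}\Psi_{y,r}$, and let $V_{x,\ell}(s)$ be that of the partial sum over $B_r(y)\subset B_\ell(x)$. If $O$ is supported in $B_R(x)$ and $\ell\ge R$, then
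\[
 \|V(s)^\dagger OV(s)-V_{x,\ell}(s)^\dagger OV_{x,\ell}(s)\|\le C_1\|O\|e^{C_1|s|-c_1\ell^\theta}.
\]
The constants $c_1,C_1>0$ depend only on $D,R,\theta,c_0,C_0$. In particular, they are independent of $L$ and of the dimension of the sites.
\end{lemma}

For $r\ge R$, let $H_{y,r}(s)$ be the sum of the $h_z(s)$ with $B_R(z)\subset B_r(y)$, and put
\begin{equation}\label{eq:a}
 a_{y,r}(s)=-\int_{\mathbb R}W(u)e^{iuH_{y,r}(s)}h_y'(s)e^{-iuH_{y,r}(s)}du .
\end{equation}
For $|u|\le cr$ we apply Lemma \ref{lem:LR}, with $\theta=1$, to the frozen Hamiltonians $\pm H(s)$. For larger $|u|$ we use the decay of $W$. This gives $\|a_{y,r}-a_{y,r-1}\|\le Ce^{-cr^{3/4}}$ for $r>R$. Hence
\[
 A(s)=\sum_y\Big(a_{y,R}(s)+\sum_{r>R}\big(a_{y,r}(s)-a_{y,r-1}(s)\big)\Big)
\]
satisfies the hypothesis of the lemma with $\theta=3/4$. If $2\ell+1<L$, its partial sum over $B_\ell(x)$ is
\begin{equation}\label{eq:Aloc}
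 A_{x,\ell}(s)=\sum_{y:\ d(x,y)\le\ell-R}a_{y,\,\ell-d(x,y)}(s).
\end{equation}

Let $V$ be $Q$, $Q^\dagger$ or $U_\tau$, with $0\le\tau\le1$. Up to a phase, $V$ is the propagator over a time at most $2J+1$ of a generator concatenated from $A(s)$, $H$ and $-A(J-s)$. Its local version $V_{x,\ell}$ is, respectively, $Q_{x,\ell}$, $Q_{x,\ell}^\dagger$ or $Q_{x,\ell}^\dagger e^{-i\tau H_{x,\ell}(J)}Q_{x,\ell}$. For every single-site operator $O_x$, Lemma \ref{lem:LR} yields
\begin{equation}\label{eq:loc}
\begin{split}
 \|V^\dagger O_xV-V_{x,\ell}^\dagger O_xV_{x,\ell}\|&\le C\|O_x\|e^{-c\ell^{3/4}},\\
 \|\Gamma_x[V]-\Gamma_x[V_{x,\ell}]\|&\le Ce^{-c\ell^{3/4}}.
\end{split}
\end{equation}
For the second line we apply the lemma to the lattice with doubled sites.

\subsection{For the number of excitations}
The operator $\widehat N=QNQ^\dagger$ counts dressed excitations. It is not conserved, but the energy controls it at all times.

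\begin{theorem}\label{thm:number}
Under (A) and (B), there is $\mu\ge c$ such that
\begin{equation}\label{eq:coercive}
 H-E_0\ge\mu\widehat N .
\end{equation}
Moreover, for $E\ge0$ and $0<\eta<1/2$ there is an integer $K$ with $1\le K\le C\big(E+\log^{1+4D/3}(n/\eta)\big)$ such that
\begin{equation}\label{eq:tail}
 \|\mathbf 1_{N>K}\,Q^\dagger\Pi_E\|\le\eta .
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1} (The operator inequality). Let $\widehat q_x=Qq_xQ^\dagger$ and $\widehat q_{x,\ell}=Q_{x,\ell}q_xQ_{x,\ell}^\dagger$. By \eqref{eq:loc} and telescoping in $\ell$, the operator $\widehat N$ is a sum of Hermitian terms supported in the balls $B_r(x)$, with norms at most $C_2e^{-\sqrt r}$. Put $\mu=\lambda/C_2$.

For $0\le\nu\le\mu$, let $e_1(\nu)\le e_2(\nu)$ be the two lowest eigenvalues of $H-E_0-\nu\widehat N$, counted with multiplicity. They are continuous, and $e_1<e_2$ by (B). Since $\widehat N\Omega=0$, zero is an eigenvalue for every $\nu$. The set $\{\nu:e_1(\nu)=0\}$ is closed and contains $0$. It is also open, because $e_2>0$ near each of its points, which forces the eigenvalue zero to be $e_1$. Thus $e_1(\mu)=0$, and this is \eqref{eq:coercive}.

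\medskip\noindent
\textbf{Step 2} (Energy transfer). We recall the argument of \cite{AKL}. Let $b=(2R+1)^D$, and let $O$ be supported on at most $m$ sites. Each site meets at most $b$ terms of $H$, and each commutator with a term adds at most $b$ sites to the support. Therefore
\[
 \|\operatorname{ad}_H^kO\|\le\|O\|\prod_{j=0}^{k-1}2b(m+jb).
\]
With $\kappa=1/(4b^2)$, the binomial series gives $\|e^{\kappa H}Oe^{-\kappa H}\|\le(1-2b^2\kappa)^{-m/b}\|O\|\le2^m\|O\|$. Hence
\begin{equation}\label{eq:AKL}
 \|(1-\Pi_{F+g})O\Pi_F\|\le2^me^{-\kappa g}\|O\|,\qquad F,g\ge0 .
\end{equation}
Choose $\ell\le C\log^{4/3}(n/\eta)$ such that $\|\widehat q_x-\widehat q_{x,\ell}\|\le\eta/(8n)$. Set $m=(2\ell+1)^D$ and $g=\kappa^{-1}\log(2^m\cdot8n/\eta)$. Applying \eqref{eq:AKL} to $\widehat q_{x,\ell}$ and summing over $x$, we get
\begin{equation}\label{eq:band}
 \|(1-\Pi_{F+g})\widehat N\Pi_F\|\le\eta/4,\qquad F\ge0 .
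\end{equation}

\medskip\noindent
\textbf{Step 3} (Iteration). Let $k=\lceil\log_2(2/\eta)\rceil$ and $K=\lceil2(E+kg)/\mu\rceil$. Write $P=\mathbf 1_{\widehat N>K}$, $P_j=\Pi_{E+jg}$ and $\beta_j=\|PP_j\|$. Let $Z$ be the inverse of $\widehat N$ on $\Ran P$, extended by zero. Then $P=Z\widehat N$, $Z=ZP$ and $\|Z\|\le1/K$, so
\[
 PP_j=Z(PP_{j+1})(P_{j+1}\widehat NP_{j+1})P_j+Z(1-P_{j+1})\widehat NP_j .
\]
For $j<k$, inequality \eqref{eq:coercive} gives $0\le P_{j+1}\widehat NP_{j+1}\le K/2$. Together with \eqref{eq:band}, this shows $\beta_j\le\beta_{j+1}/2+\eta/4$. Since $\beta_k\le1$, we obtain $\beta_0\le2^{-k}+\eta/2\le\eta$, which is \eqref{eq:tail}. Finally, $kg\le C\log^{1+4D/3}(n/\eta)$.
\end{proof}

\begin{remark}
Assumption (B) enters only through \eqref{eq:coercive}. Relative bounds of this kind are used to prove stability for weak perturbations of solvable models \cite{BHM,MZ}; Step 1 argues in the opposite direction. Markov's inequality alone would give $K$ of order $E/\eta^2$, which would destroy the linear dependence on $t$ below.
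\end{remark}

\section{Improved cost bounds}

\subsection{For one layer of gates}
We use two standard facts.
\begin{itemize}
\item[(F1)] Block-encodings can be multiplied, and their normalizations then multiply. If $X_1,\dots,X_p$ are block-encoded with normalizations $\alpha_i$, then $\sum c_iX_i$ is block-encoded with normalization $\sum|c_i|\alpha_i$, using each circuit once, with controls, and $\poly(p)$ further gates \cite{GSLW}.
\item[(F2)] Let $X(s)$, $0\le s\le s_0$, be Hermitian with Lipschitz constant $\beta$. Suppose that it is block-encoded with normalization $\alpha$ at cost $\mathcal C\poly(k)$, controlled on a register holding $k$ binary digits of $s/s_0$. Then its propagator is implemented with error $\eta$ at cost $\mathcal C\poly(1+\alpha s_0,\log(2+\beta s_0^2),\log(1/\eta))$ \cite{LW,KSB}.
\end{itemize}
Both constructions remain valid when the given block-encodings are controlled on additional registers.

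\begin{lemma}\label{lem:gate}
Let $2\ell+1<L$, and let $V$ be $Q$, $Q^\dagger$ or $U_\tau$. The unitary $\sum_x|x\rangle\langle x|\otimes\Gamma_x[V_{x,\ell}]$ can be implemented with error $\eta$ at cost $\poly(\ell,\log n,\log(1/\eta))$. Here the target register represents the doubled ball $B_\ell(x)$, indexed by offsets from $x$.
\end{lemma}

\begin{proof}
Let $m=(2\ell+1)^D$. Everything below is controlled on $x$, and the addresses of the local terms are computed by adding fixed offsets to $x$. For $s\in[j,j+1]$ we have $h_z(s)=(j+1-s)h_z(j)+(s-j)h_z(j+1)$. These two weights are produced by comparing the digits of $s-j$ with a uniformly superposed register. By (F1), we can block-encode $h_y'$ and every $H_{y,r}(s)$ with $B_r(y)\subset B_\ell(x)$, with normalizations at most $2$ and $m$. By (F2), we can then implement $e^{iuH_{y,r}(s)}$, controlled on $s$, with error $\delta$ at cost $\poly(m,1+|u|,\log n,\log(1/\delta))$.

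It remains to implement $Q_{x,\ell}$. In \eqref{eq:a}, discard the range $|u|>u_0=C\log^{4/3}(1/\delta)$, which contributes at most $\delta$. Divide $[-u_0,u_0]$ into $O(mu_0)$ intervals of length at most $1/(2m)$. On each of them, replace
\[
 Y(u)=e^{iuH_{y,r}(s)}h_y'e^{-iuH_{y,r}(s)}
\]
by its interpolant at $p$ Chebyshev nodes. Since $\|Y^{(p)}\|\le2(2m)^p$ and the Lebesgue constant is at most $Cp$, the interpolation error is at most $Cp/p!$. For $p=\lceil C\log(1/\delta)\rceil$, we obtain $O(mu_0p)$ nodes $u_i$ and real weights $c_i$, independent of $x,y,r,s$, such that
\[
 \Big\|a_{y,r}(s)-\sum_ic_iY(u_i)\Big\|\le2\delta,\qquad \sum_i|c_i|\le Cp .
\]
Insert this into \eqref{eq:Aloc}. The result is a Hermitian generator within $2m\delta$ of $A_{x,\ell}(s)$. On each $[j,j+1]$ its Lipschitz constant is $\poly(m,u_0,p)$, and by (F1) it is block-encoded with normalization $Cmp$ in terms of the exponentials above.

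Take $\delta=c\eta/m$ and apply (F2) on each of the $J$ intervals. The exponentials are called $\poly(m,\log(1/\eta))$ times, so it suffices to implement each with error $\eta/\poly(m,\log(1/\eta))$. Finally, $\Gamma_x[V_{x,\ell}]$ is a product of one swap and at most six factors $Q_{x,\ell}^{\pm1}$ or $e^{\pm i\tau H_{x,\ell}(J)}$.
\end{proof}

\begin{lemma}\label{lem:layer}
The encoding $\cE$ can be implemented exactly on $\cH^{(M)}$ with $n\polylog(2n)$ gates.

Next, let $X\subset\Lambda$ be a set whose membership is decided by $\poly(\ell,\log n)$ Boolean gates, and suppose that the balls $B_\ell(x)$, $x\in X$, are disjoint. Let $G_x$ be a unitary on the doubled ball $B_\ell(x)$ that fixes its all-zero state, and put $G=\prod_{x\in X}G_x$. Suppose that $\sum_x|x\rangle\langle x|\otimes G_x$ is implemented with error $\delta$ at cost $\mathcal C$. Then a circuit of cost $M\big(C\mathcal C+\poly(\ell,\log n)\big)$ sends $\cE\phi$ to $\cE G\phi$ with error $M\delta\|\phi\|$, whenever $\phi$ and $G\phi$ both lie in $\cH^{(M)}$.
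\end{lemma}

\begin{proof}
Suppose that two injective encodings of a finite set can each be computed from the other by a Boolean circuit of size $z$. Then a reversible circuit of size $O(z)$ converts one into the other and clears its work space \cite{Bennett}. We combine this with Batcher's network \cite{Batcher}, which sorts $k$ records with $O(k\log^2k)$ comparisons. Blank records are always sorted last.

To compute the list from the full configuration, form one record per site, blank the unoccupied ones, sort, and keep the first $M$. For the converse, append one marked empty record for each site and sort by site. Let each marked record copy the content of an adjacent unmarked record with the same site, if there is one, and sort the marked records to the front. This proves the first claim.

For the second claim, partition $\Lambda$ into \emph{cells}: the balls $B_\ell(x)$, $x\in X$, labelled by their centres, and the remaining single sites. Each cell has at most $m=(2\ell+1)^D$ sites. The label of the cell containing a given site is found by testing the $m$ possible centres. Let $\cE'$ encode a configuration with at most $M$ non-empty cells by the sorted and padded list of records (flag $1$, label, content of the whole cell).

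To pass from $\cE$ to $\cE'$, turn each site record into a cell record with one non-zero field, and sort by label. Merge each record with those among the next $m-1$ that have the same label, blank all but the first record with each label, and sort again. To pass back, split each cell record into $m$ site records, blank the unoccupied ones, sort, and keep the first $M$. The conversion is therefore exact on $\cH^{(M)}$, and it costs $M\poly(\ell,\log n)$ gates.

In each of the $M$ records of $\cE'\phi$, apply $G_x$ to the content if the flag is $1$ and the label $x$ is in $X$. Since $G_x$ fixes the all-zero state, it preserves the span of the non-zero contents, and it has no effect on an empty cell. The labels and their order are therefore still correct, and the resulting vector is exactly $\cE'G\phi$. The $M$ approximate gates contribute an error of at most $M\delta\|\phi\|$. Inverting the conversion completes the proof.
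\end{proof}

\subsection{For the long-time evolution}

\begin{theorem}\label{thm:main}
Under (A) and (B), for all $E\ge0$, $t\ge1$ and $0<\eps<1/2$, there is a circuit of cost
\[
 \tO(n+Et)
\]
that implements $e^{-itH}$ on $\Ran\Pi_E$ with error $\eps$, up to a global phase. The circuit depends on the Hamiltonian only through the oracle and the constants $D,\sigma,R,J,\Delta,\lambda$. It consists of an encoder of cost $\tO(n)$, then a circuit of cost $\tO((1+E)t)$ acting on $\tO(1+E)$ qubits, and then the inverse of the encoder.
\end{theorem}

\begin{proof}
If $E<\Delta$, the subspace is spanned by $\Omega$ and the empty circuit suffices. So let $E\ge\Delta$, which gives $1+E\le CE$. Put
\[
 \eta=\frac{\eps}{18n^2t},
\]
and choose $R\le\ell\le C\log^{4/3}(1/\eta)$ so that the constant $Ce^{-c\ell^{3/4}}$ in \eqref{eq:loc} is at most $\eta$. If $L\le2\ell+1$, then $n=\tO(1)$, and we apply (F1) and (F2) directly to $H$ on each of the $T$ time steps. From now on, $L>w:=2\ell+1$.

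\medskip\noindent
\textbf{Step 1} (Local gates that fix the vacuum). Write $\Gamma_x=\Gamma_x[U_\tau]$, and let $\Gamma_{x,\ell}$ be its local approximation in \eqref{eq:loc}. The unitary $\Gamma_x$ fixes the product state $\vac\otimes\vac$. Hence $v=\Gamma_{x,\ell}|0\rangle$ is within $\eta$ of the all-zero state $|0\rangle$ of the doubled ball.

On a two-dimensional subspace containing $v$ and $|0\rangle$, take an element of $SU(2)$ that maps $v$ to $|0\rangle$. Extend it by the identity to a unitary $\Theta_x$. The two eigenvalues on that subspace are conjugate, so $\|\Theta_x-1\|=\|(\Theta_x-1)v\|\le\eta$. Thus $G_x=\Theta_x\Gamma_{x,\ell}$ satisfies
\begin{equation}\label{eq:G}
 G_x|0\rangle=|0\rangle,\qquad\|G_x-\Gamma_{x,\ell}\|\le\eta,\qquad\|G_x-\Gamma_x\|\le2\eta .
\end{equation}
We never have to construct $\Theta_x$: the circuit of Lemma \ref{lem:gate} already implements $\sum_x|x\rangle\langle x|\otimes G_x$ with error $2\eta$, at cost $\tO(1)$.

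\medskip\noindent
\textbf{Step 2} (One encoded time step). Divide $\mathbb Z/L\mathbb Z$ into consecutive intervals of length $w$, except for the last, whose length lies in $[w,2w)$. Colour a site by the positions of its $D$ coordinates within their intervals. There are $\chi\le\min\{n,(2w)^D\}$ colours. Distinct sites of one colour are at distance at least $w$, so their balls of radius $\ell$ are disjoint. Let $G^{(i)}$ be the product of the $G_x$ of colour $i$, and set
\[
 \widetilde U=S\,G^{(\chi)}\cdots G^{(1)}.
\]
Because the $\Gamma_x$ commute, \eqref{eq:swap} and \eqref{eq:G} give
\begin{equation}\label{eq:stepnorm}
 \|\widetilde U-U_\tau\otimes U_\tau^\dagger\|\le2n\eta .
\end{equation}
Take $K$ from Theorem \ref{thm:number}, and put
\[
 M=\min\{n,\ K(4\ell\chi+1)^D\}=\tO(1+E).
\]
Since each $G_x$ fixes the all-zero state, one layer can create occupied sites only within distance $2\ell$ of sites that are already occupied. So a vector in $\cH^{(\min\{K,n\})}$ remains in $\cH^{(M)}$ after each of the $\chi$ layers. The swap $S$ merely exchanges the two halves of each content field. By Lemma \ref{lem:layer}, there is therefore a circuit $\mathcal U$ of cost $\tO(1+E)$ that sends $\cE\phi$ to $\cE\widetilde U\phi$ for every such vector $\phi$, with error at most $2\chi M\eta\|\phi\|\le2n^2\eta\|\phi\|$. It acts on $\tO(1+E)$ qubits.

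\medskip\noindent
\textbf{Step 3} (The global error). For a unit vector $\psi\in\Ran\Pi_E$ and $0\le j\le T$, define
\[
 \phi_j=Q^\dagger e^{-ij\tau(H-E_0)}\psi\otimes\vac,\qquad \phi_j'=(\mathbf 1_{N\le K}\otimes1)\phi_j .
\]
The exact evolution preserves $\Ran\Pi_E$, so \eqref{eq:tail} gives $\|\phi_j-\phi_j'\|\le\eta$ for every $j$. Also $\phi_{j+1}=(U_\tau\otimes U_\tau^\dagger)\phi_j$, because $U_\tau^\dagger$ fixes $\vac$. By \eqref{eq:stepnorm},
\[
 \|\widetilde U\phi_j'-\phi_{j+1}'\|\le2n\eta+2\eta .
\]
Both vectors on the left lie in $\cH^{(M)}$, where $\cE$ is isometric. Suppressing zero ancillas, we obtain $\|\mathcal U\cE\phi_j'-\cE\phi_{j+1}'\|\le6n^2\eta$. As $\mathcal U$ is unitary and $T\le2t$, it follows that
\begin{equation}\label{eq:middle}
 \|\mathcal U^T\cE\phi_0'-\cE\phi_T'\|\le12n^2t\eta .
\end{equation}
Note that the cut-off has been applied only to the exact solution. No bound on the energy of the approximate solution is needed.

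\medskip\noindent
\textbf{Step 4} (The encoder). Apply \eqref{eq:swap} with $V=Q^\dagger$, and replace each factor by the circuit of Lemma \ref{lem:gate}. This implements $Q^\dagger\otimes Q$ with error $2n\eta$ at cost $\tO(n)$. By Lemma \ref{lem:layer}, $\cE$ also costs $\tO(n)$. The inverses of these circuits send $\cE\phi_T'$, together with the stored copy of $\Omega$, to within $\eta+2n\eta$ of $e^{-it(H-E_0)}\psi$ with zero ancillas. The total error is at most
\[
 2(2n\eta+\eta)+12n^2t\eta\le18n^2t\eta=\eps . \qedhere
\]
\end{proof}

\begin{remark}
The result extends to invertible phases in the following sense. Suppose that $H$ can be stacked with a second Hamiltonian, with ground state $\Omega'$, so that the combined system satisfies (A) and (B). The state $\psi\otimes\Omega'$ has the same excitation energy as $\psi$. Hence Theorem \ref{thm:main} applies, with the added cost of preparing $\Omega'$ and undoing this preparation. That cost does not depend on $t$.
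\end{remark}

\section{Sharpness and applications}

\subsection{Lower bounds}
Both terms in Theorem \ref{thm:main} are needed.

\begin{theorem}
Let $L$ be large, $1\le E\le n$ and $t\ge8\pi$. Consider the Hamiltonians $H_\gamma=\gamma N$, $1/2\le\gamma\le3/4$, with $\sigma=1$. They satisfy (A) and (B) with uniform constants. A single oracle circuit that implements every $e^{-itH_\gamma}$ on $\Ran\Pi_E$ with error $1/4$, up to a phase, makes at least $Et/14$ queries and has cost $\Omega(n/\log n)$. Moreover, for some $\gamma$, every circuit without oracle calls that does this needs at least $n/2$ gates.
\end{theorem}

\begin{proof}
The straight path from $N$ verifies (A), and (B) follows from the stability of $N$ quoted in Section 2. Let the oracle for $\gamma q_x$ flip its ancilla when the site is in the state $|0\rangle$, and rotate the ancilla by the angle $\arccos\gamma$ otherwise. Then $\|\cO_\gamma-\cO_{\gamma'}\|\le2|\gamma-\gamma'|$.

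Let $k=\lfloor E\rfloor$ and $\psi=(\vac+|1^k0^{n-k}\rangle)/\sqrt2$, so that $\psi\in\Ran\Pi_E$. For $\gamma=1/2$ and $\gamma'=1/2+\pi/(kt)$, the two exact final states are orthogonal. The two outputs of the circuit are therefore at distance at least $\sqrt2-1/2$. Changing the $q$ oracle calls one at a time, as in \cite{BBBV}, shows that this distance is at most $2\pi q/(kt)$. Since $k\ge E/2$, we get $q\ge Et/14$.

Next choose $\gamma$ with $\gamma t\in\pi+2\pi\mathbb Z$. The state with $|+\rangle$ at one site and $|0\rangle$ elsewhere lies in $\Ran\Pi_E$, and the evolution turns that $|+\rangle$ into $|-\rangle$. So the circuit must act on every site. A gate acts on at most two qubits, and a query on $O(\log n)$.
\end{proof}

The bound $Et/14$ concerns queries. We do not claim such a lower bound on the number of gates for an explicitly given Hamiltonian.

\subsection{Lloyd's bound}
The conjecture of \cite{Lloyd,BRSSZ} is formulated in terms of the mean energy.

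\begin{corollary}
Assume (A) and (B) with a translation-invariant path. Let $\psi$ be any unit vector, and let $\overline E=\langle\psi,(H-E_0)\psi\rangle$. Then $e^{-itH}\psi$ can be obtained from $\psi$, with error $\eps$ and up to a phase, by a circuit of $\tO(n+\eps^{-2}\overline Et)$ one- and two-qubit gates.
\end{corollary}

\begin{proof}
For $E=16\overline E/\eps^2$, Markov's inequality gives $\|(1-\Pi_E)\psi\|\le\eps/4$. Apply Theorem \ref{thm:main} with error $\eps/2$, and replace each query by $O(1)$ gates.
\end{proof}

\subsection{Classical computation of real-time correlations}
Static local expectation values in the trivial phase can be computed classically in quasi-polynomial time \cite{Huang}. Theorem \ref{thm:main} extends this to long-time dynamics, where a direct computation inside the light cone takes time exponential in $t^D$.

\begin{corollary}
Assume (A) and (B), with the matrices $h_x(j)$ given explicitly. Let $O_x$ and $O_y'$ be single-site operators of norm at most one. Then $\langle\Omega,O_xe^{-it(H-E_0)}O'_y\Omega\rangle$ can be computed classically with error $\eps$ in $\exp(\polylog(nt/\eps))$ arithmetic operations.
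\end{corollary}

\begin{proof}
Use the parameters in the proof of Theorem \ref{thm:main}. If $L\le2\ell+1$, diagonalize $H$. Otherwise, by \eqref{eq:AKL}, the vector $O_y'\Omega$ is within $\eta$ of $\psi=\Pi_EO_y'\Omega$ for some $\Delta\le E\le C\log(1/\eta)$. By \eqref{eq:loc}, the vectors
\[
 v=Q_{x,\ell}^\dagger O_x^\dagger Q_{x,\ell}\vac,\qquad v'=Q_{y,\ell}^\dagger O'_yQ_{y,\ell}\vac
\]
are within $\eta$ of $Q^\dagger O_x^\dagger\Omega$ and $Q^\dagger O_y'\Omega$, respectively. Each involves at most $w^D\le M$ sites, so it can be computed to high accuracy in $\exp(\tO(1))$ operations. By \eqref{eq:tail} and \eqref{eq:middle}, the correlation differs from
\[
 \big\langle\cE(v\otimes\vac),\ \mathcal U^T\cE(v'\otimes\vac)\big\rangle
\]
by at most $6\eta+12n^2t\eta\le\eps$. The circuit $\mathcal U$ acts on $\tO(1)$ qubits, so this number can be evaluated by multiplying out its gates. Running the argument with $\eps/2$ leaves room for the numerical errors.
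\end{proof}

\section{Conclusions}
For stable Hamiltonians in the trivial gapped phase, low-energy dynamics can be simulated at cost $\tO(n+Et)$ instead of $\tO(nt)$, with the energy measured from the true ground state. The bound is optimal up to logarithms in the query model, and it gives Lloyd's bound for this class up to logarithms and an additive term. The argument uses gates between distant qubits to sort the excitations, and it uses the product form of the dressed vacuum. It does not cover intrinsic topological order, symmetry-broken phases or gapless systems, and whether a similar bound holds for these remains open.

\end{document}
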